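\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}

\title{A Borsuk--Ulam-type discrepancy theorem\\ and the depth of center flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Borsuk--Ulam-type theorem for discrepancy: every odd continuous
family of signed measures, parametrized by a sphere of large dimension,
contains one that is small on all sets of a given set system of polynomial
growth.

We apply it to flats all of whose hyperplanes nearly bisect a measure.
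Let $\rho(d,k)$ be the largest half-space depth that can be guaranteed for a
flat of codimension $k$, for every probability measure in $\R^d$.
For all $2\le k\le d$ we show that, up to a power of $\log d$,
\[
\frac12-\rho(d,k)\quad\text{equals}\quad
\Bigl(\frac kd\Bigr)^{\frac12+\frac1{2(k-1)}}.
\]
For large $d$ this disproves the center flat conjecture of Bukh,
Matou\v sek, and Nivasch in every codimension $3\le k\le d/(\log d)^{C}$.
We also show that there is always a $j$-dimensional flat of depth at least
$cj/(d\log(2d/j))$, which is optimal up to the logarithm.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Borsuk--Ulam theorems for Stiefel manifolds produce $k$ mutually orthogonal
hyperplanes that satisfy finitely many equipartition conditions; see
Musin~\cite{Mus26}. Here we ask for $k$ orthogonal hyperplanes that remain
almost bisecting \emph{however they are rotated about their intersection}.
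This is the center flat problem. It interpolates between the existence of a
bisecting hyperplane and the centerpoint theorem, and its answer was
conjectured by Bukh, Matou\v sek, and Nivasch~\cite{BMN}.

Theorems~\ref{thm:main} and~\ref{thm:low} solve the problem up to
logarithmic factors, in all dimensions and codimensions. The answer differs
from the conjectured one. There are now infinitely many conditions, so we
cannot impose them all as equations. Theorem~\ref{thm:BU} shows how
finitely many nonlinear equations can control all of them.

The topological results are proved in Section~2. Section~3 reduces the
problem to finite sets in isotropic position. The estimates for the depth
are proved in Section~4.

\subsection{Borsuk--Ulam theorem for discrepancy}

Let $W$ be an $M\times N$ matrix with entries in $\{0,\pm1\}$, and let
$s\ge1$. We say that $W$ has \emph{growth $s$} if, for every $t\ge1$, the
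restrictions of its rows to any $t$ columns form at most $3t^s$ distinct
vectors. Put
\begin{equation}\label{eq:delta}
\delta_n=70\,\bigl(\log(9MN)\bigr)^{3/2}\;n^{-\frac12-\frac1{2s}}.
\end{equation}

\begin{thm}\label{thm:BU}
Let $W$ have growth $s$, and let $n\ge1$. For every continuous odd map
$\nu:\Sp^n\to\R^N$ there is $z\in\Sp^n$ such that
\[
\|W\nu(z)\|_\infty\le\delta_n\,\|\nu(z)\|_1 .
\]
\end{thm}

The exponent in~\eqref{eq:delta} is the one in Matou\v sek's bound for the
normalized discrepancy of $n$ points~\cite{Mat}, which is tight for
half-spaces by a theorem of Alexander~\cite{Alex}. In discrepancy theory the
signs of the points are chosen freely. In Theorem~\ref{thm:BU} the choice is
restricted to an arbitrary odd family.

\subsection{Bisecting hyperplanes and center flats}

All measures below are Borel probability measures. The \emph{depth} of an
affine flat $L\subset\R^d$ with respect to $\mu$ is the infimum of $\mu(H)$
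over the closed half-spaces $H\supset L$. If $\mu$ vanishes on hyperplanes,
depth at least $\frac12-\varepsilon$ means that every hyperplane through $L$
bisects $\mu$ with error at most $\varepsilon$.

Let $\rho_m(d,k)$ be the supremum of all $\alpha$ such that any $m$ measures
in $\R^d$ admit a flat of codimension $k$ of depth at least $\alpha$ for each
of them. We write $\rho=\rho_1$; clearly $\rho_m\le\rho$.

We have $\rho(d,1)=\frac12$. Rado's centerpoint theorem~\cite{Rado} gives
$\rho(d,d)=1/(d+1)$ and, after a projection, the \emph{Rado bound}
$\rho(d,k)\ge1/(k+1)$. The center transversal theorem~\cite{Dol,ZV} extends
this bound to $m\le d-k+1$ measures.

\medskip

\noindent{\bf Center flat conjecture} (\cite{BMN}, see also \cite{MP}).
{\em For $1\le k\le d$,}
\begin{equation}\label{eq:conj}
\rho(d,k)\ \ge\ \frac{d-k+1}{2d-k+1}\ =\ \frac12-\frac{k-1}{2(2d-k+1)}.
\end{equation}

The case $k=2$ follows from the equipartition into $4d-2$ wedges proved
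in~\cite{BMN}. For $1<k<d$, Magazinov and P\'or~\cite{MP} improved the Rado
bound to $\frac1{k+1}+\frac1{3(k+1)^3}$; see \cite{BKM} for several measures.
Klartag's theorem on nearly radial marginals~\cite{Kla} implies that
$\rho(d,k)\to\frac12$ when $k$ is fixed and $d\to\infty$.

\subsection{The depth of center flats}

For $k\ge2$ put
\[
\theta_k=\frac12+\frac1{2(k-1)}.
\]

\begin{thm}\label{thm:main}
There are absolute constants $C$ and $d_0$ such that for all $d\ge d_0$,
$2\le k\le d$, and $m\ge1$,
\begin{equation}\label{eq:main}
(\log d)^{-C}\Bigl(\frac kd\Bigr)^{\theta_k}
\ \le\ \frac12-\rho_m(d,k)\ \le\
m\,(\log d)^{C}\Bigl(\frac kd\Bigr)^{\theta_k}.
\end{equation}
\end{thm}

The conjecture~\eqref{eq:conj} implies $\frac12-\rho(d,k)\le k/(2d)$. This
agrees with $\theta_2=1$. For $k\ge3$, however, $\theta_k\le3/4$, and we
obtain:

\begin{cor}\label{cor:false}
For $d\ge d_0$, the center flat conjecture is false in every codimension
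$3\le k\le d/(\log d)^{4C}$.
\end{cor}

For example, $\rho(d,3)=\frac12-d^{-3/4+o(1)}$. The counterexamples are
uniform measures on finite sets in general position.

When the flat has small dimension, the relevant quantity is the depth itself.
Here the conjectured order of magnitude is correct up to one logarithm.

\begin{thm}\label{thm:low}
There is an absolute constant $c>0$ such that for $1\le j<d$,
\[
\frac{c\,j}{d\,\log(2d/j)}\ \le\ \rho(d,d-j)\ \le\ \frac{j+1}{d+1}.
\]
\end{thm}

In particular, there is always a flat of dimension $\lfloor d/2\rfloor$ whose
depth is at least an absolute constant. The bounds of \cite{Rado,MP} are of
order $1/d$ in this case.

These results can be stated in the manner of~\cite{Mus26}. The least
dimension in which any $m$ measures vanishing on hyperplanes have $k$
orthogonal common bisectors is $m+k-1$ \cite[Proposition~4.1]{Mus26}. Let
$\Delta_\varepsilon(m,k)$ be the least $d$ with
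$\rho_m(d,k)\ge\frac12-\varepsilon$. Projection shows that $\rho_m(d,k)$ is
nondecreasing in $d$, so Theorem~\ref{thm:main} gives:

\begin{cor}
For fixed $m\ge1$ and $k\ge2$, we have
$\Delta_\varepsilon(m,k)=\varepsilon^{-2+2/k+o(1)}$ as $\varepsilon\to0$.
\end{cor}

\begin{remark}
We do not determine the logarithmic factors, and we do not decide
\eqref{eq:conj} for flats of small dimension, such as lines. The conjecture
of Ramos on equipartitions by finitely many hyperplanes was recently
disproved by Sober\'on~\cite{Sob}, and for two hyperplanes by
Frick~\cite{Fri}. Our examples do not use their constructions.
\end{remark}

\section{The zero theorems}

We first show, by Morse theory, that the signed measures of large discrepancy
admit an odd map to a sphere of small dimension. We then prove the zero
theorem to which this map will be applied.

Bounding a homotopy dimension by counting eigenvalues of a Hessian goes back
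to Andreotti and Frankel~\cite{AF}. Freezing a few constraints and estimating
a trace on the remaining subspace is a standard step in algorithmic
discrepancy theory; see~\cite{LM,PV}.

\begin{lemma}\label{lem:morse}
If $W$ has growth $s$ and $n\ge1$, then the set
\[
\Sigma=\{\nu\in\R^N:\ \|\nu\|_1=1,\ \|W\nu\|_\infty\ge\delta_n\}
\]
admits a continuous odd map to $\Sp^{n-1}$.
\end{lemma}

\begin{proof}
If $n<6$, then $\delta_n>1$ and $\Sigma$ is empty. Let $n\ge6$, and put
\[
\Lambda=\log(9MN),\qquad r=24\Lambda n^{-1/s},\qquad \lambda=\sqrt{48r/n}.
\]
Then $2\lambda\Lambda<\delta_n$. Denote the rows of $W$ by $W_u$.

\medskip
\noindent{\bf Step 1: An even function.}
Let $a_i(\nu)=(\nu_i^2+N^{-2})^{1/2}$ and $a=\sum_ia_i$. On the bounded convex
open set $\Omega=\{a<3\}$ define
\[
\Phi(\nu)=\lambda\log\Bigl(\frac1M\sum_u\cosh\frac{W_u\nu}{\lambda}\Bigr)
-\lambda\sum_i\int_0^{\nu_i}\operatorname{arsinh}(Nt)\,dt
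-\frac{\lambda}{3-a(\nu)}.
\]
This function is smooth and even, tends to $-\infty$ at $\partial\Omega$, and
satisfies $\Phi(0)<0$. On $\Sigma$ we have $a\le2$ and
\[
\Phi\ge\delta_n-\lambda\log(2M)-\lambda\log(3N)-\lambda
\ge\delta_n-2\lambda\Lambda>0.
\]
The Hessian of the first term of $\Phi$ is $\lambda^{-1}$ times a variance,
and $1/(3-a)$ is convex. Hence at each $\nu\in\Omega$ there is a probability
vector $(\pi_u)$ such that
\begin{equation}\label{eq:hess}
\nabla^2\Phi(h,h)\le\frac1\lambda\sum_u\pi_u(W_uh)^2
-\lambda\sum_i\frac{h_i^2}{a_i}.
\end{equation}

\noindent{\bf Step 2: The Hessian is negative definite in codimension at
most $3n/4$.}
Fix $\nu\in\Omega$. Draw $t=\lfloor(n/6)^{1/s}\rfloor\ge n^{1/s}/12$ columns
independently, with probabilities $a_i/a$. Two rows that differ on a set of
columns of probability greater than $r$ agree on the sample with probability
at most $e^{-rt}\le e^{-2\Lambda}<M^{-2}$. So some sample separates all such
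pairs. Choose one representative row for each pattern on this sample. There
are at most $3t^s\le n/2$ representatives, and the representative $u'$ of a
row $u$ satisfies
\[
\sum_ia_i(W_{ui}-W_{u'i})^2\le4ra\le12r.
\]
Thus the nonnegative form $Q(h)=\sum_u\pi_u(W_uh-W_{u'}h)^2$ has trace at most
$12r$ with respect to the Euclidean structure $\sum_ih_i^2/a_i$. At most
$12r/\lambda^2=n/4$ of its eigenvalues are at least $\lambda^2$. Intersect the
span of the remaining eigenvectors with the kernels of all representative
rows. This subspace has codimension at most $3n/4$. On it the right side
of~\eqref{eq:hess} equals $Q(h)/\lambda-\lambda\sum_ih_i^2/a_i$, which is
negative for $h\ne0$.

\medskip
\noindent{\bf Step 3: Morse theory.}
Choose a regular value $b\in(\Phi(0),0)$. Then $Y=\{\Phi\ge b\}$ is a compact
symmetric manifold with boundary that contains $\Sigma$ and misses $0$.
Approximate $-\Phi$ in the $C^2$ topology by a Morse function on $Y/\pm$ that
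equals $-\Phi$ near the boundary. The property in Step~2 survives a small
perturbation, so all critical points have index less than $n$. Therefore
$Y/\pm$ is homotopy equivalent to a CW complex of dimension at most $n-1$.
The classifying map of the double cover $Y\to Y/\pm$ can then be deformed into
$\R P^{n-1}$, and it lifts to an odd map $Y\to\Sp^{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BU}]
Extend the map of Lemma~\ref{lem:morse} to a continuous map from the unit
sphere of $\|\cdot\|_1$ to $\R^n$, take its odd part, and extend by
homogeneity. We obtain a continuous odd map $\xi:\R^N\to\R^n$ with
\begin{equation}\label{eq:xi}
\xi(\nu)=0\quad\Longrightarrow\quad\|W\nu\|_\infty\le\delta_n\|\nu\|_1.
\end{equation}
The Borsuk--Ulam theorem gives a zero of $z\mapsto\xi(\nu(z))$.
\end{proof}

We shall need a form of~\eqref{eq:xi} that depends only on $W\nu$ and allows
an error.

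\begin{prop}\label{prop:Xi}
If $W$ has growth $s$ and $n\ge1$, there is a continuous odd map
$\Xi_n:\R^M\to\R^n$ such that, whenever $f=W\nu+e$ and $\Xi_n(f)=0$,
\[
\|f\|_\infty\le2\delta_n\|\nu\|_1+2\|e\|_\infty .
\]
\end{prop}

\begin{proof}
Let $\nu_f$ be the minimizer of the strictly convex coercive function
\[
\nu'\longmapsto\|f-W\nu'\|_\infty^2+\delta_n^2(\|\nu'\|_1^2+\|\nu'\|_2^2).
\]
It is continuous and odd in $f$. Set $\Xi_n(f)=\xi(\nu_f)$. If this vanishes,
then~\eqref{eq:xi} and minimality give
\[
\|f\|_\infty\le\|f-W\nu_f\|_\infty+\delta_n\|\nu_f\|_1
\le\bigl(2\|e\|_\infty^2+4\delta_n^2\|\nu\|_1^2\bigr)^{1/2}.\qedhere
\]
\end{proof}

Let $\mathcal T$ be the complete binary tree with root $o$ and levels
$0,\ldots,J$. Write $|v|$ for the level of a vertex $v$, and $v^*$ for the
sibling of $v\ne o$. Given positive integers $n_0,\ldots,n_J$, put
\begin{align*}
Z&=\{(z_v):\ z_v\in\Sp^{n_{|v|}},\ z_{v^*}=-z_v\text{ for }v\ne o\},\\
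R&=\{(y_v):\ y_v\in\R^{n_{|v|}},\ y_{v^*}=-y_v\text{ for }v\ne o\}.
\end{align*}
The group $\Gamma=\mathbb Z/2\times\operatorname{Aut}\mathcal T$ acts on both
spaces. Automorphisms permute the indices. The generator of $\mathbb Z/2$
negates only $z_o$ in $Z$, and negates every $y_v$ in $R$.

The next lemma is a variant of the Borsuk--Ulam theorem in the proof of
Gromov's waist inequality~\cite{Gro,Mem}. We prove it by counting the zeros of
one model map, as in~\cite{Mus12}.

\begin{lemma}\label{lem:tree}
Every continuous $\Gamma$-equivariant map $Z\to R$ vanishes somewhere.
\end{lemma}

\begin{proof}
The action on $Z$ is free, since a nontrivial automorphism interchanges some
pair of siblings. Also $\dim Z=\dim R$. Let $\bar z_v$ be $z_v$ without its
last coordinate, and let $t$ be the last coordinate of $z_o$. The map
$y_o=\bar z_o$, $y_v=t\bar z_v$ $(v\ne o)$ is equivariant. It vanishes exactly
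when every $z_v$ is a pole. These zeros are nondegenerate, and there are
$2^{2^J}=|\Gamma|$ of them. So the bundle $Z\times_\Gamma R$ over the closed
manifold $Z/\Gamma$ has a transverse section with one zero. Its top
Stiefel--Whitney class is nonzero, and every section has a zero.
\end{proof}

\section{Bisection of measures: isotropic position}

Put $D=d+1$. A finite set $X\subset\Sp^{D-1}$ with uniform probability measure
$\mu$ is \emph{isotropic} if
\[
D\int\ip ux^2\,d\mu(x)=|u|^2\qquad\text{for all }u\in\R^D.
\]
Forster's theorem~\cite{For} concerns a finite set of at least $D$ vectors in
$\R^D$, any $D$ of which are linearly independent. It says that the set
becomes isotropic under a map $x\mapsto Tx/|Tx|$ with $T$ linear and
invertible. Random projections after such a normalization were used
in~\cite{Kla}.

\begin{lemma}\label{lem:reduce}
Let $\alpha>0$. Suppose that for every isotropic set $X\subset\Sp^{D-1}$,
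partitioned into parts $X_1,\ldots,X_m$ of equal size, there is a $k\times D$
matrix $A$ such that
\[
\mu\{x\in X_i:\ip u{Ax}>0\}\ge\alpha/m
\qquad\text{for all }i\text{ and all }u\in\Sp^{k-1}.
\]
Then $\rho_m(d,k)\ge\alpha$.
\end{lemma}

\begin{proof}
First consider uniform measures on $m$ disjoint sets of the same size at least
$D$, whose union is in general position in $\R^d$. Apply Forster's theorem to
the vectors $(p,1)$, and take the matrix $A$ given by the hypothesis. For
$u\ne0$ the affine function $p\mapsto\ip u{AT(p,1)}$ takes both signs, so it
is not constant. Hence $L=\{p:AT(p,1)=0\}$ is a flat of codimension $k$. A
closed half-space containing $L$ contains the positivity set of one of these
functions. So $L$ has depth at least $\alpha$ for each measure.

Arbitrary measures $\mu_1,\ldots,\mu_m$ are weak limits of measures of this
kind. By tightness the corresponding flats $L_n$ meet a fixed ball, so we may
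assume that $L_n\to L$. A closed half-space $H$ with $L\subset\partial H$ is a
limit of closed half-spaces $H_n$ with $L_n\subset\partial H_n$. Inside any
fixed ball, $H_n$ eventually lies in the closed $\varepsilon$-neighborhood of
$H$. By tightness and weak convergence, this neighborhood has $\mu_i$-measure
at least $\alpha$. Let $\varepsilon\to0$.
\end{proof}

The next lemma says that a random projection of an isotropic set obeys the
same exponential moment bounds as $D$ independent points. A Gaussian vector,
matrix, or linear map always has independent standard normal entries.

\begin{lemma}\label{lem:BL}
Let $X$ be isotropic, let $G$ be a Gaussian $k\times D$ matrix, and let $g$ be
a Gaussian vector in $\R^k$. For bounded Borel functions $\phi_x:\R^k\to\R$,
\[
\E\exp\Bigl(D\int\phi_x(Gx)\,d\mu(x)\Bigr)
\le\max_{x\in X}\bigl(\E e^{\phi_x(g)}\bigr)^D.
\]
\end{lemma}

\begin{proof}
The geometric Brascamp--Lieb inequality (see~\cite{Bar}) states that
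\[
\int\prod_x f_x(B_xG)^{c_x}\,dG\le\prod_x\Bigl(\int f_x\Bigr)^{c_x}
\]
for integrable $f_x\ge0$, provided that $c_x>0$ and the linear maps $B_x$
satisfy $B_xB_x^*=\mathrm{Id}$ and $\sum_xc_xB_x^*B_x=\mathrm{Id}$. By isotropy
these conditions hold for $B_xG=Gx$ and $c_x=D/|X|$. Take for $f_x$ the
Gaussian density multiplied by $e^{\phi_x}$.
\end{proof}

\section{Proof of the theorems on center flats}

\subsection{Flats of small dimension}

The argument is close to the Gaussian proof of the Garnaev--Gluskin theorem on
sections of the cross-polytope~\cite{GG}.

\begin{proof}[Proof of Theorem~\ref{thm:low}]
For the upper bound, take the uniform measure on the vertices of a simplex.
The affine functions vanishing on a given $j$-flat form a space of dimension
$d-j$, so one of them equals $-1$ at $d-j$ vertices. The half-space where it
is nonnegative contains at most $j+1$ vertices.

For the lower bound, let $X$ be isotropic and $0<\alpha\le1/4$. Put
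$\bar x=\int x\,d\mu$, and consider the compact set
\[
S=\{u\in\Sp^{D-1}:\ \ip u{\bar x}=0,\ \mu\{x:\ip ux>0\}\le\alpha\}.
\]
We look for a $j\times D$ matrix whose kernel misses $S$, and may assume
$S\ne\varnothing$. For $u\in S$, the Cauchy--Schwarz inequality gives
$\int|\ip ux|\,d\mu=2\int\ip ux_+\,d\mu\le2\sqrt{\alpha/D}$. Hence, for
$g\in\R^D$ and $t>0$,
\[
\ip gu=D\int\ip gx\ip ux\,d\mu
\le2t\sqrt{\alpha D}+\sqrt D\Bigl(\int(|\ip gx|-t)_+^2\,d\mu\Bigr)^{1/2}.
\]
For Gaussian $g$, the last integral has mean at most $e^{-t^2/2}$. With
$t^2=2\log(1/\alpha)$ we obtain
$\E\max_{u\in S}\ip gu\le4\sqrt{\alpha D\log(1/\alpha)}$.

For a Gaussian $j\times D$ matrix $G$, Gordon's inequality~\cite{Gor} gives
\[
\E\min_{u\in S}|Gu|\ge\sqrt{j/2}-\E\max_{u\in S}\ip gu.
\]
The right side is positive if $j>32\alpha D\log(1/\alpha)$. This holds for
$\alpha=cj/(d\log(2d/j))$ with $c$ small enough. For some $G$, the space
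$\ker G\cap\bar x^\perp$ then misses $S$ and has dimension at least $d-j$.
Take $d-j$ independent vectors in it as the rows of $A$, and apply
Lemma~\ref{lem:reduce}.
\end{proof}

From now on $d$ is sufficiently large, $2\le k\le d$, and
$\ell=\lceil\log d\rceil$. All implied constants are absolute, and $c'$
denotes a positive absolute constant that may change from line to line.

\subsection{Lower bound: sets without deep flats}

We prove the left inequality in~\eqref{eq:main}; it suffices to take $m=1$.
We construct a set whose directions remain well separated in every projection,
and show that this forces an unbalanced half-space. Put $N=d\ell^8$.

\begin{lemma}\label{lem:points}
There is an absolute constant $c>0$ with the following property. Put
\[
\gamma=\begin{cases}1-cN^{-2/(k-1)},&k\le\ell^6,\\ \ell^{-2},&k>\ell^6.\end{cases}
\]
There are points $x_1,\ldots,x_N\in\R^d$ such that:
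\begin{enumerate}
\item[\rm(i)] $\sum_i\ip e{x_i}^2\le4N$ for every unit vector $e$;
\item[\rm(ii)] for every $k\times d$ matrix $P$ with orthonormal rows and every
$b\in\R^k$ with $|b|\le5$, there is a set $I$ of at least $0.9N$ indices such
that the vectors $p_i=Px_i+b$ and $y_i=p_i/|p_i|$ satisfy
\[
|p_i|\ge c\sqrt k,\qquad|\ip{y_i}{y_j}|\le\gamma\qquad(i,j\in I,\ i\ne j).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take independent Gaussian vectors $x_i$. Property (i) holds with probability
$1-o(1)$ by the standard bound for the norm of a Gaussian matrix.

Fix $P$ and $b$. The $p_i$ are independent with law
$\mathcal N(b,\mathrm{Id})$. Call $i$ \emph{bad} if $|p_i|<2c\sqrt k$, or if
$|\ip{y_i}{y_j}|>\gamma-N^{-3}$ for some $j<i$. We find a bound $q$ for the
probability of this event given $p_1,\ldots,p_{i-1}$. The first alternative
has probability at most $(4c)^k$, by the volume of the ball.

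Let $k\le\ell^6$. The density of $p_i$ is at most $e^{13}2^{k/2}$ times that
of $\mathcal N(0,2\,\mathrm{Id})$. Two opposite caps of angular radius $t$ in
$\Sp^{k-1}$ have normalized measure at most $\sin^{k-1}t$, and here
$\sin^2t\le4cN^{-2/(k-1)}$. So the second alternative has probability at most
$e^{13}2^{k/2}(4c)^{(k-1)/2}$. For small $c$ we may take $q=2^{-20}$.

Let $k>\ell^6$. If $i$ is bad and $|p_i|\ge2c\sqrt k$, then
$|\ip{p_i}{y_j}|\ge c\sqrt k\,\ell^{-2}$ for some $j<i$. Since
$k\ell^{-4}>\ell^2$, the Gaussian tail bound allows us to take
$q=\exp(-c'k\ell^{-4})\le2^{-20}$.

In both cases, the probability of more than $N/10$ bad indices is at most
\[
2^Nq^{N/10}\le q^{N/20}\le\exp(-c'dk\ell^2).
\]
The set of pairs $(P,b)$ has an $N^{-5}$-net of size $\exp(O(dk\ell))$. Fix
points satisfying (i) for which every pair in the net has at most $N/10$ bad
indices. By (i), $|x_i|\le2\sqrt N$, so passing from the net to a nearby pair
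moves each $p_i$ by at most $N^{-4}$. For indices that are not bad, the inner
products $\ip{y_i}{y_j}$ change by $O(N^{-4})$. These indices form $I$.
\end{proof}

Replace each $x_i$ by a cluster of $N^2$ points within distance $N^{-10}$ of
$x_i$, so that the resulting set $X$ of $N^3$ points is in general position.
Let $\mu$ be the uniform measure on $X$.

Consider any flat $L=\{x:Px+b=0\}$ of codimension $k$, where $P$ has
orthonormal rows. If $|b|>5$, then by (i) the half-space $\ip b{Px+b}\le0$
meets at most $N/4$ clusters, and $L$ has depth at most $1/4$. So assume that
$|b|\le5$, and take $I$ and $y_i$ from (ii). For $x\in X$ put
$y(x)=(Px+b)/|Px+b|$, with $y(x)=0$ if $x\in L$. Define
\[
F(u)=\int\sgn\ip u{y(x)}\,d\mu(x),\qquad\delta=\max_{u\in\R^k}|F(u)|.
\]
Every hyperplane has measure at most $N^{-2}$, so $L$ has depth at most
$\frac12-\frac\delta2+N^{-2}$. It therefore suffices to prove that
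\begin{equation}\label{eq:goal}
\delta\ge\ell^{-O(1)}(k/d)^{\theta_k}.
\end{equation}

\begin{lemma}\label{lem:test}
Let $\psi:[-1,1]\to[-1,1]$ satisfy $|\psi(t)|\le N^{-2}$ for
$t^2\le(1+\gamma)/2$, and $\psi(t)\ge0.9$ for $t\ge1-N^{-9}$. Put
$\Theta(y)=\sum_{i\in I}\psi(\ip y{y_i})$. Then $|\Theta|\le2$ on the unit
ball, and $\int\Theta(y(x))\,d\mu\ge\frac12$.
\end{lemma}

\begin{proof}
For $|y|\le1$ and distinct $i,j\in I$ we have
$\ip y{y_i}^2+\ip y{y_j}^2\le1+\gamma$. So all terms of $\Theta(y)$ but one
are at most $N^{-2}$ in absolute value, and $|\Theta|\le1+1/N$. If $x$ lies in
the cluster of $i\in I$, then $|y(x)-y_i|\le N^{-9}$, and
$\Theta(y(x))\ge0.9-1/N$. The integral is at least $0.81-0.1-1/N$.
\end{proof}

\subsubsection*{Case 1: $k\le\ell^6$}

We use a quadratic mean, as in the classical lower bounds for
discrepancy~\cite{Alex}. Recall that $\arcsin t=\sum_{q\text{ odd}}a_qt^q$ on
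$[-1,1]$, with $a_q\ge c'q^{-3/2}$. For a Gaussian vector $g\in\R^k$,
\[
\delta^2\ge\E F(g)^2
=\frac2\pi\iint\arcsin\ip{y(x)}{y(x')}\,d\mu\,d\mu
=\frac2\pi\sum_{q\text{ odd}}a_q\Bigl|\int y(x)^{\otimes q}\,d\mu\Bigr|^2.
\]
Put $Q=8\log N/(1-\gamma)\le N^3$. For odd $q\in[Q,2Q]$, Lemma~\ref{lem:test}
applies to $\psi(t)=t^q$. So the tensor $V=\sum_{i\in I}y_i^{\otimes q}$
satisfies
\[
|V|^2=\sum_{i\in I}\Theta(y_i)\le2N,\qquad
\Bigl\langle V,\int y(x)^{\otimes q}\,d\mu\Bigr\rangle\ge\frac12.
\]
Hence $|\int y(x)^{\otimes q}d\mu|^2\ge1/(8N)$ for each such $q$, and
\[
\delta^2\ge c'Q^{-1/2}N^{-1}\ge c'\ell^{-1/2}N^{-2\theta_k}.
\]
Since $N=d\ell^8$ and $k\le\ell^6$, this proves~\eqref{eq:goal}.

\subsubsection*{Case 2: $k>\ell^6$}

The quadratic mean misses a factor $\sqrt k$. To recover it, we differentiate
a smoothing of $F$ along the vector field
\[
h(g)=\sum_{i\in I}\cos(\omega\ip g{y_i})\,y_i,\qquad\omega=\ell^2,
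\]
where $g\in\R^k$ is Gaussian. Put $H(g)=\max_{x\in X}|\ip{h(g)}{y(x)}|$.

\medskip
\noindent{\bf Step 1: The size of the field.}
Let $e\in\R^k$ be a unit vector. Lemma~\ref{lem:points} gives
$\sum_{i\in I}\ip e{y_i}^2=O(N/k)$. Expand $\ip{h(g)}e^{2\ell}$ into
exponentials with frequencies $\omega\sum_in_iy_i$, where $n_i\in\mathbb Z$ and
$\sum|n_i|\le2\ell$. If $(n_i)\ne0$, then
\[
\Bigl|\sum_in_iy_i\Bigr|^2\ge(1-2\ell\gamma)\sum_in_i^2\ge\frac12.
\]
These terms contribute at most $N^{2\ell}e^{-\omega^2/4}\le1$ to the mean. The
terms with $(n_i)=0$ add up to the $2\ell$-th moment of
$\sum_i\ip e{y_i}\cos\vartheta_i$, with independent uniform angles
$\vartheta_i$. By Khintchine's inequality this moment is at most
$(O(\ell N/k))^{\ell}$. Summing over the at most $N^3\le e^{6\ell}$ vectors
$e=y(x)$ and taking the $2\ell$-th root, we get
\begin{equation}\label{eq:H}
\E H(g)=O\bigl(\sqrt{\ell N/k}\bigr).
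\end{equation}

\noindent{\bf Step 2: An upper bound for the derivative.}
Let $\Psi(t)=\sqrt{2/\pi}\int_0^te^{-r^2/2}dr$. The function
$u\mapsto\int\Psi(\ip u{y(x)})\,d\mu$ is the Gaussian convolution of $F$, so it
is bounded by $\delta$. For fixed $g$ put
\[
f(t)=\int\Psi\bigl(\ip{\omega g+t\,h(g)}{y(x)}\bigr)\,d\mu(x),\qquad t\in\R.
\]
Then $|f|\le\delta_1:=\max(\delta,1/d)$. The Fourier representation of $\Psi'$
gives $|\Psi^{(\ell)}|\le\ell^{\ell/2}$, so
$|f^{(\ell)}|\le\ell^{\ell/2}H(g)^\ell$. The Landau--Kolmogorov
inequality~\cite{Kol} on $\R$ states that
$\|f'\|_\infty\le2\|f\|_\infty^{1-1/\ell}\|f^{(\ell)}\|_\infty^{1/\ell}$. As
$\delta_1^{-1/\ell}\le d^{1/\ell}<3$, it yields
\begin{equation}\label{eq:LK}
|f'(0)|\le6\sqrt\ell\,\delta_1H(g).
\end{equation}

\noindent{\bf Step 3: The mean of the derivative.}
For unit vectors $y,y'$ with $\ip y{y'}=t$, write
$\ip g{y'}=t\ip gy+\sqrt{1-t^2}\,g'$, where $g'$ is standard normal and
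independent of $\ip gy$. Two Gaussian integrations give
\[
\E\bigl[\Psi'(\omega\ip gy)\cos(\omega\ip g{y'})\bigr]
=b_\omega\exp\Bigl(-\frac{\omega^4(1-t^2)}{2+2\omega^2}\Bigr),
\]
where
\[
b_\omega=\sqrt{\frac2{\pi(1+\omega^2)}}\,
\exp\Bigl(-\frac{\omega^2}{2+2\omega^2}\Bigr)\ge\frac{c'}\omega.
\]
Lemma~\ref{lem:test} applies to
$\psi(t)=t\exp(-\omega^4(1-t^2)/(2+2\omega^2))$, and so
\[
\E f'(0)=b_\omega\int\Theta(y(x))\,d\mu\ge c'\ell^{-2}.
\]
Together with \eqref{eq:H} and~\eqref{eq:LK}, this gives
$\delta_1\ge c'\ell^{-3}\sqrt{k/N}=c'\ell^{-7}\sqrt{k/d}$. The right side
exceeds $1/d$, so $\delta_1=\delta$. Since $\theta_k\ge1/2$, we
obtain~\eqref{eq:goal}. This proves the left inequality
in~\eqref{eq:main}.\qed

\subsection{Upper bound: existence of deep flats}

We prove the right inequality in~\eqref{eq:main}. We may assume that $m\le d$,
since otherwise it is trivial. Let $X=X_1\sqcup\dots\sqcup X_m$ and $\mu$ be as
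in Lemma~\ref{lem:reduce}. It suffices to find a matrix $A$ with
\begin{equation}\label{eq:want}
\mu\{x\in X_i:\ip u{Ax}>0\}\ge\frac1{2m}-\ell^{O(1)}(k/d)^{\theta_k}
\end{equation}
for all $i$ and all $u\in\Sp^{k-1}$. Below, $|A|$ denotes the Frobenius norm.

\subsubsection*{Case 1: $k>\ell$ (a random projection)}

Let $G$ be a Gaussian $k\times D$ matrix. Fix $i$ and a unit vector $u'$, and
put $Y=\mu\{x\in X_i:\ip{u'}{Gx}>1/D\}$. Then $\E Y\ge1/(2m)-1/D$.
Lemma~\ref{lem:BL} and Hoeffding's lemma give
$\E e^{tD(\E Y-Y)}\le e^{Dt^2/8}$. Hence $Y<\E Y-\varepsilon$ has probability
at most $e^{-2D\varepsilon^2}$.

Take $\varepsilon=2\sqrt{k\log D/D}$, and let $u'$ range over a $D^{-3}$-net of
$\Sp^{k-1}$ with at most $D^{4k}$ points. With positive probability
$|G|\le D^2$ and $Y\ge\E Y-\varepsilon$ for all $i$ and $u'$. If
$|u-u'|\le D^{-3}$, then $\ip{u'}{Gx}>1/D$ implies $\ip u{Gx}>0$. So $A=G$
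satisfies~\eqref{eq:want}, because
$(k/d)^{\theta_k}\ge e^{-1/2}\sqrt{k/d}$ for $k>\ell$.

\subsubsection*{Case 2: $k\le\ell$ (a tree of projections)}

A direct application of Theorem~\ref{thm:BU} controls only a finite net of
directions. It may produce a projection in which much of the measure lies very
close to a hyperplane, and then the net is not enough. We therefore consider a
whole tree of projections, with small perturbations at each level. Such
concentration will be rare on average over the tree, and
Lemma~\ref{lem:tree} will let us correct the errors at all levels at once.

Choose $J$ with $D/4<2^J\le D/2$, and put
\[
n_j=2^{J-j},\qquad K=D^J,\qquad w=K^{-2},\qquad
\eta=w^{J+1},\qquad\tau_j=3Kw^{j+1}.
\]
Let $\mathcal U$ be an $\eta$-net of $\Sp^{k-1}$ with at most $(3/\eta)^k$
points, and let $\kappa=\log(2|\mathcal U|)/D$. Then $\log(1/\eta)=O(\ell^3)$
and $\kappa=O(\ell^4/D)$.

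\medskip
\noindent{\bf Step 1: The family of projections.}
Let $Z$ be the space in Lemma~\ref{lem:tree}. For $z\in Z$ and a vertex $v$
with path $o=v_0,v_1,\ldots,v_j=v$ from the root, define
\[
\zeta_v=z_o\otimes\frac{(1,z_{v_1})}{\sqrt2}\otimes\dots
\otimes\frac{(1,z_{v_j})}{\sqrt2}.
\]
These tensors lie in a space $H_j$ of dimension at most $D^{J+1}$. Siblings
carry opposite unit vectors, so the $2^j$ tensors of level $j$ form an
orthonormal frame. Take independent Gaussian linear maps $G_j$ from $H_j$ to
the space of $k\times D$ matrices, and set
\[
A_v=A_v(z)=\sum_{i=0}^{j}w^i\,G_i\zeta_{v_i}.
\]
For $u\in\mathcal U$ let $S_v(u)=\{x\in X:|\ip u{A_vx}|\le\tau_j\}$, and put
\[
\beta_v=\max_{I\subseteq\mathcal U}
\Bigl[\mu\Bigl(\bigcup_{u\in I}S_v(u)\Bigr)-\kappa|I|\Bigr]\ \ge0.
\]

\noindent{\bf Step 2: Concentration is rare.}
We claim that the maps $G_j$ can be chosen so that $\|G_j\|\le K$ and, for some
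$B=O(\ell^4)$,
\begin{equation}\label{eq:beta}
\sum_{|v|=j}\beta_v\le B\qquad\text{for all }z\in Z\text{ and }0\le j\le J.
\end{equation}
The mean square of the Frobenius norm of $G_j$ is at most $D^{J+3}$. So all
the norm bounds hold with probability $1-o(1)$.

Define $S_v'$ and $\beta_v'$ as above, with $2\tau_j$ in place of $\tau_j$. Fix
$z$ and $j$, and condition on $G_0,\ldots,G_{j-1}$. By orthonormality, the
matrices $G_j\zeta_v$ with $|v|=j$ are independent and Gaussian. Each
$\ip u{A_vx}$ is normal with standard deviation $w^j$, so $x\in S_v'(u)$ with
probability at most $6Kw=6/K$. For $|I|\le D$, Lemma~\ref{lem:BL} gives
\[
\E\exp\Bigl(D\mu\Bigl(\bigcup_{u\in I}S_v'(u)\Bigr)\Bigr)
\le(1+12D/K)^D\le2.
\]
A set with $|I|>D$ has $\kappa|I|>1$ and cannot attain the maximum. Hence
\[
\E e^{D\beta_v'}\le2\sum_{t\ge0}|\mathcal U|^te^{-D\kappa t}=4.
\]
By independence, $\sum_{|v|=j}\beta_v'>B$ has probability at most
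$4^{D}e^{-DB}$.

A point of $Z$ is described by at most $D$ coordinates on each level. So $Z$
has a net of size at most $(3/\eta^2)^{(J+1)D}=\exp(O(D\ell^4))$ that
approximates every $z_v$ within $\eta^2$. For a suitable $B=O(\ell^4)$, with
probability $1-o(1)$ we have $\sum_{|v|=j}\beta_v'\le B$ for all $j$ and all
points of the net. Moving $z$ to the net changes $A_v$ by at most
$2K(J+1)\eta^2\le\tau_j$. Thus $\beta_v$ at $z$ is at most $\beta_v'$ at the
net point, and~\eqref{eq:beta} follows. Fix such maps $G_j$.

\medskip
\noindent{\bf Step 3: The equivariant map.}
Let $W_0$ have rows indexed by $\mathcal U$, and let its columns be the
distinct vectors $(\sgn\ip uy)_{u\in\mathcal U}$, $y\in\R^k$, that have no zero
entry. Let $W$ be block diagonal with $m$ copies of $W_0$. Any $t$ hyperplanes
through the origin cut $\R^k$ into at most $2t^{k-1}$ regions. It follows that
$W_0$ has at most $2|\mathcal U|^{k-1}$ columns, and that $W$ has growth $k-1$.
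So the numbers~\eqref{eq:delta} satisfy
\[
\delta_n\le\ell^{O(1)}n^{-\theta_k}.
\]

Let $q$ be uniform in the unit ball of $\R^k$, and put
$\sigma(t)=\E\sgn(t+\eta q_1)$. This function is continuous and odd, and equals
$\sgn t$ for $|t|\ge\eta$. For each $y\in\R^k$, the vector
\[
(\sigma(\ip uy))_{u\in\mathcal U}=\E\,(\sgn\ip u{y+\eta q})_{u\in\mathcal U}
\]
is a convex combination of columns of $W_0$. For a leaf $v$ define
\[
f_v(i,u)=\int_{X_i}\sigma(\ip u{A_vx})\,d\mu(x),
\qquad1\le i\le m,\quad u\in\mathcal U.
\]
For any other vertex $v$, let $f_v$ be the average of these vectors over the
leaves below $v$. With the maps of Proposition~\ref{prop:Xi}, set
\[
y_o=\Xi_{n_0}(f_o),\qquad y_v=\Xi_{n_{|v|}}(f_v-f_{v^*})\quad(v\ne o).
\]
Automorphisms of $\mathcal T$ permute the vectors $f_v$, and negating $z_o$
negates all of them. We have therefore defined a continuous equivariant map
$Z\to R$. By Lemma~\ref{lem:tree}, it has a zero $z$, which we now fix.

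\medskip
\noindent{\bf Step 4: The error at each level.}
We have $f_o=W\nu$ with $\|\nu\|_1\le1$. So Proposition~\ref{prop:Xi} gives
\begin{equation}\label{eq:root}
\|f_o\|_\infty\le2\delta_{n_0}.
\end{equation}

Let $v$ have level $j<J$ and children $v',v''$. Choose $I\subseteq\mathcal U$
to maximize $\mu(\bigcup_{u\in I}S_v(u))-2\kappa|I|$, and let $E_v$ be the
corresponding union. Comparison with the empty set gives
$\mu(E_v)\ge2\kappa|I|$, and hence $\mu(E_v)\le2\beta_v$. Comparison with
$I\cup\{u\}$ gives $\mu(S_v(u)\setminus E_v)\le2\kappa$ for every
$u\in\mathcal U$.

The matrix at any leaf below $v$ differs from $A_v$ by at most $2Kw^{j+1}$. So
a point $x\notin S_v(u)$ makes the same contribution, with the sign of
$\ip u{A_vx}$, at all these leaves. It therefore contributes nothing to the
coordinates $(i,u)$ of $f_{v'}-f_{v''}$. Splitting $X$ into $E_v$ and its
complement, we obtain
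\[
f_{v'}-f_{v''}=W\nu+e,\qquad\|\nu\|_1\le2\mu(E_v)\le4\beta_v,
\qquad\|e\|_\infty\le4\kappa.
\]
Since $f_v=\frac12(f_{v'}+f_{v''})$, Proposition~\ref{prop:Xi} gives, for each
child $v'$,
\begin{equation}\label{eq:child}
\|f_{v'}-f_v\|_\infty\le4\delta_{n_{j+1}}\beta_v+4\kappa.
\end{equation}

\noindent{\bf Step 5: Choosing a leaf.}
Let $v$ be a uniformly random leaf. By~\eqref{eq:beta}, the mean of $\beta$ at
its ancestor of level $j$ is at most $2^{-j}B$. Adding \eqref{eq:root}
and~\eqref{eq:child} along the path, we get
\[
\E\bigl(\|f_v\|_\infty+\beta_v\bigr)\le2\delta_{n_0}
+\sum_{j<J}\bigl(4\cdot2^{-j}B\,\delta_{n_{j+1}}+4\kappa\bigr)+2^{-J}B.
\]
Because $\theta_k\le1$, we have
$2^{-j}n_{j+1}^{-\theta_k}\le2\cdot2^{-J\theta_k}$. So some leaf $v$ satisfies
\[
\|f_v\|_\infty+\beta_v+\kappa\le\ell^{O(1)}d^{-\theta_k}.
\]

Given $u\in\Sp^{k-1}$, choose $u'\in\mathcal U$ with $|u-u'|\le\eta$. We have
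$|A_v|\le2K$ and $\tau_J=3K\eta$. Thus every $x\notin S_v(u')$ satisfies
$\sgn\ip u{A_vx}=\sigma(\ip{u'}{A_vx})=\pm1$. Also
$\mu(S_v(u'))\le\beta_v+\kappa$. Hence
\[
\mu\{x\in X_i:\ip u{A_vx}>0\}\ge\frac1{2m}+\frac12f_v(i,u')-\beta_v-\kappa
\ge\frac1{2m}-\ell^{O(1)}d^{-\theta_k}.
\]
This is~\eqref{eq:want} for $A=A_v$, and the proof of Theorem~\ref{thm:main} is
complete.\qed

\end{document}
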